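\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Restricted volumes and non-K\"ahler loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}
\newcommand{\ddbar}{\sqrt{-1} \partial \overline{\partial}}
\newcommand{\Null}{\textnormal{Null}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ti}[1]{\tilde{#1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\begin{abstract}
Collins and Tosatti proved that if a pseudoeffective $(1,1)$ class on a compact K\"ahler manifold has a Zariski decomposition, then its non-K\"ahler locus is the union of the subvarieties with zero numerical restricted volume. We give a short proof, which includes the case of nef classes. Their extension theorem for K\"ahler currents is replaced by one explicit supremum, which is plurisubharmonic by the Cauchy-Schwarz inequality. With one more lemma, the same method removes the assumption on the Zariski decomposition, as they conjectured.
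\end{abstract}
\maketitle

\section{Introduction}
Let $(X^n,\omega)$ be a compact connected K\"ahler manifold and $\alpha$ a closed real $(1,1)$ form whose class $[\alpha]$ is pseudoeffective. Following Boucksom \cite{Bo2}, the non-K\"ahler locus $E_{\rm nK}(\alpha)$ is the intersection of the singular sets of the K\"ahler currents with analytic singularities in $[\alpha]$ (so it is $X$ when $[\alpha]$ is not big), and the non-nef locus is $E_{\rm nn}(\alpha)=\bigcup_{\ve>0}E_{\rm nK}(\alpha+\ve\omega)\subset E_{\rm nK}(\alpha)$.

Let $V\subset X$ be an irreducible analytic subvariety of dimension $k>0$. The numerical restricted volume \cite{BoT,CT22} of $[\alpha]$ along $V$ is zero if $V\subset E_{\rm nn}(\alpha)$, and otherwise it is
\begin{equation}\label{voldef}
\langle \alpha^{k}\rangle_{X|V}=\lim_{\ve\downarrow 0}\sup_{T}\int_{V_{\rm reg}} ((T+\ve\omega)|_{V_{\rm reg}})_{\rm ac}^{k}.
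\end{equation}
Here $T\geq-\ve\omega$ runs over the currents in $[\alpha]$ with analytic singularities which do not contain $V$, and ac stands for the absolutely continuous part. The null locus $\Null(\alpha)$ is the union of those $V$ for which this number vanishes. Collins and Tosatti proposed the following in \cite{CT22}:

\begin{conj}\label{conjec}
Every pseudoeffective class $[\alpha]$ on a compact K\"ahler manifold satisfies
$$E_{\rm nK}(\alpha)=\Null(\alpha).$$
More precisely, $\langle\alpha^{\dim V}\rangle_{X|V}=0$ for each irreducible component $V$ of $E_{\rm nK}(\alpha)$.
\end{conj}

Write $[\alpha]=P+N$ for the divisorial Zariski decomposition \cite{Bo2}, which is recalled in Section \ref{sect3}. One says that $[\alpha]$ has a Zariski decomposition when $P$ is nef, which is automatic on surfaces. Our first goal is a simple proof of the main result of \cite{CT22}:

\begin{thm}[Collins-Tosatti]\label{main}
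Conjecture \ref{conjec} is true for every class which has a Zariski decomposition, and hence for all pseudoeffective classes when $\dim X=2$.
\end{thm}

The proof in \cite{CT22} compares the non-K\"ahler loci and the restricted volumes of $[\alpha]$ and $P$, and then applies to $P$ the transcendental version of Nakamaye's theorem \cite{Nak} proved in \cite{CT15} (see \cite{To} for an exposition and \cite{HP} for singular spaces). The hard step is the extension theorem \cite[Theorem 3.2]{CT15}. There one starts from a K\"ahler current with analytic singularities on $V$, and resolves these singularities to get estimates which allow local extensions to be patched near their poles. The result is a current on a pinched neighborhood of $V$, which is then glued to a global one.

We use none of the results of \cite{CT15,CT22}. Instead, when $V$ is smooth, we extend a potential $\vp$ from $V$ by a coordinate version of the formula
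\begin{equation}\label{idea}
x\mapsto\sup_{y\in V}\left(\vp(y)+a\log\frac{d(x,V)}{d(x,y)}\right),
\end{equation}
with $a>0$ small. In flat space this is a supremum of pullbacks of $\vp$ by linear retractions onto $V$, shifted by constants, so it is plurisubharmonic. A change of coordinates moves it by at most $Ca$, {\em however singular $\vp$ is}, and so passing from flat space to $X$ costs only $O(a)$ in positivity. The singularities of $\vp$ therefore never have to be regularized, resolved or estimated. Extension, patching and gluing become a single elementary step, Lemma \ref{glue}. Apart from standard local theory and an embedded resolution of $V$, the proof needs only two basic facts about big classes, stated in Section \ref{sect3}, which also underlie \cite{CT22}.

Since the loss of positivity does not depend on $\vp$, we are free to let $\vp$ vary with $a$. This leads to a stronger statement:

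\begin{thm}\label{general}
Conjecture \ref{conjec} is true.
\end{thm}

To our knowledge this is new. Besides Theorem \ref{main}, it was known for classes of $\mathbb{R}$-divisors on projective manifolds, by Ein-Lazarsfeld-Musta\c{t}\u{a}-Nakamaye-Popa \cite{ELMNP} (see \cite[Proposition 1.4]{CT22}), and for components $V$ of codimension one, by Witt Nystr\"om \cite{WN} and Vu \cite{Vu}. In particular, the results on moving Seshadri constants in \cite[Theorems 1.6, 1.7 and 7.3]{CT22} now hold unconditionally.

Several ideas below are borrowed. The plan of gluing a K\"ahler current on $V$ to a global one, whose poles have been made mild using nefness, is that of \cite{CT15}. Patching nearly equal potentials with small cutoff functions goes back to Richberg \cite{Ri}, see also \cite{Dem,BK}, and \eqref{idea} is a scale-invariant relative of the usual sup-convolution. Ning-Wang-Zhou \cite{NWZ} extended K\"ahler currents using a holomorphic retraction of a whole neighborhood of $V$, when one exists. Their theorem, like those of \cite{CT14,DRWXZ} and the recent general one of \cite{NPSWZ}, requires the ambient form to be positive, so it does not apply directly to our situation. The further ideas used for Theorem \ref{general} are credited in Section \ref{sect4}.

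The gluing lemma is proved in Section \ref{sect2}, and Theorem \ref{main} in Section \ref{sect3}. Section \ref{sect4}, which is not needed for Theorem \ref{main}, contains the proof of Theorem \ref{general}.

\section{A gluing lemma}\label{sect2}
We write $d$ for the distance of the ambient K\"ahler metric, and $\PSH(X,\theta)$ for the set of quasi-psh functions $u\not\equiv-\infty$ with $\theta+\ddbar u\geq 0$. The symbol $O(1)$ denotes a constant which is independent of the points involved, but may depend on all other data.

We will use the following consequence of the sub-mean value inequality. An upper semicontinuous function $\Phi\not\equiv-\infty$ on a connected manifold is $\theta$-psh provided that it is {\em supported} at each point $x_0$ where it is finite, meaning that near $x_0$ there is a $\theta$-psh function $f\leq\Phi$ with $f(x_0)=\Phi(x_0)$.

\begin{lem}\label{glue}
Let $V\subsetneq X$ be a compact connected complex submanifold. There is a constant $A>0$, which depends only on $X,V$ and $\omega$, with the following property. Let $\theta$ be a closed real $(1,1)$ form on $X$, let $a>0$, and let
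$$w\in\PSH(X,\theta),\quad \vp\in\PSH(V,\theta-Aa\omega).$$
Suppose that for some continuous $r:V\to[0,\infty)$, not identically zero, we have
\begin{equation}\label{hyp}
\vp(y)+a\log\frac{d(x,V)}{r(y)}\leq w(x)+O(1),
\end{equation}
for all $x\in X\backslash V$ and $y\in V$ with $d(x,y)\leq r(y)$. Then there is $\Phi\in\PSH(X,\theta)$ with $\Phi|_V\not\equiv-\infty$.
\end{lem}
\begin{proof}
Cover $V$ by finitely many coordinate balls $U_i$, each relatively compact in a chart with coordinates $z_i=(z_i',z_i'')$ in which $V=\{z_i'=0\}$. For $x\in U_i\backslash V$ and $y\in U_i\cap V$, the functions
$$L_i(x,y)=\log\frac{|z_i'(x)|}{|z_i(x)-z_i(y)|}\leq 0,\qquad L(x,y)=\log\frac{d(x,V)}{d(x,y)}$$
satisfy $|L_i-L|\leq C_0$ for some constant $C_0$. Multiplying a partition of unity by a large constant, we get smooth functions $\chi_i\geq 0$ on $V$, with compact supports $K_i\subset U_i\cap V$, such that $\max_i\chi_i>2C_0+2$ everywhere on $V$. We choose $A$ so that $\ddbar\chi_i\geq -A\omega$ on $V$ for all $i$.

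Write $\theta=\ddbar\rho_i$ on $U_i$. Given $x\in X\backslash V$, call a pair $(i,y)$ admissible if $y\in K_i$ and $d(x,y)\leq r(y)$. Multiplying $r$ by a small constant preserves \eqref{hyp}, so we may assume that admissibility implies $x\in U_i$ and $|\rho_i(x)-\rho_i(y)|\leq a$. For admissible pairs let
$$F_i(x,y)=(\vp+a\chi_i+\rho_i)(y)-\rho_i(x)+aL_i(x,y).$$
The function $\vp+a\chi_i+\rho_i$ is psh on $U_i\cap V$, and
\begin{equation}\label{compare}
F_i(x,y)=\vp(y)+aL(x,y)+a\chi_i(y)+ae_i(x,y),\quad |e_i|\leq C_0+1.
\end{equation}
By \eqref{hyp} and \eqref{compare}, after adding a constant to $w$ we have
\begin{equation}\label{edge}
F_i(x,y)\leq w(x)\quad\textrm{whenever }d(x,y)=r(y).
\end{equation}
On $X\backslash V$ we define
$$\Phi(x)=\max\Big(w(x),\sup_{(i,y)\textrm{ admissible}}F_i(x,y)\Big).$$
Admissibility is a closed condition, the $K_i$ are compact, and the $F_i$ are upper semicontinuous and bounded above. Hence $\Phi$ is upper semicontinuous and bounded above, and the supremum is achieved when there is an admissible pair.

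We check that $\Phi$ is supported at any given $x_0\in X\backslash V$ where it is finite. If $\Phi(x_0)=w(x_0)$ we use $w$. Otherwise $\Phi(x_0)=F_i(x_0,y_0)>w(x_0)$ for some admissible $(i,y_0)$. Then $d(x_0,y_0)<r(y_0)$ by \eqref{edge}. Also $\chi_i(y_0)>0$, since otherwise, by \eqref{compare}, an index $j$ with $\chi_j(y_0)>2C_0+2$ would give a larger value. Thus $(i,y)$ is admissible for $x$ whenever $(x,y)$ is close to $(x_0,y_0)$.

In the coordinates $z=z_i$ write $x_0=(p',p'')$ and $y_0=(0,p''+q)$, and consider the linear retraction onto $V$ given by
$$R(z',z'')=\left(0,\ z''+\frac{\langle z',p'\rangle}{|p'|^2}\,q\right).$$
It maps $x_0$ to $y_0$, and by Cauchy-Schwarz
$$\frac{|z-R(z)|^2}{|z'|^2}\leq 1+\frac{|q|^2}{|p'|^2},$$
with equality at $x_0$. This says that $L_i(x,R(x))\geq L_i(x_0,y_0)$. So for $x$ near $x_0$,
$$\Phi(x)\geq F_i(x,R(x))\geq(\vp+a\chi_i+\rho_i)(R(x))-\rho_i(x)+aL_i(x_0,y_0).$$
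The right hand side is $\theta$-psh and equals $\Phi(x_0)$ at $x_0$, as required.

Therefore $\Phi$ is $\theta$-psh on $X\backslash V$, and being bounded above it extends to a $\theta$-psh function on $X$. Finally, pick $y\in V$ with $r(y)>0$ and $\vp(y)>-\infty$, and $i$ with $y\in K_i$. Let $x\to y$ with $z_i''(x)=z_i''(y)$. Then $L_i(x,y)=0$, and so
$$\Phi(y)\geq\limsup\Phi(x)\geq\lim F_i(x,y)\geq\vp(y)>-\infty,$$
which completes the proof.
\end{proof}

\section{Classes with a Zariski decomposition}\label{sect3}
We will use the following two facts about a compact K\"ahler manifold $Y$ and a closed real $(1,1)$ form $\beta$ on it.

\begin{itemize}
\item[(I)] If $[\beta]$ is big, then it contains a K\"ahler current with analytic singularities exactly along $E_{\rm nK}(\beta)$, and the potential of every K\"ahler current in $[\beta]$ equals $-\infty$ on $E_{\rm nK}(\beta)$. This comes from Demailly's regularization \cite{Dem}, see \cite[Theorem 3.17]{Bo2}.
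\item[(II)] Let $\vol_Y(\beta)$ be the supremum of $\int_Y S_{\rm ac}^{\dim Y}$ over the closed positive currents $S\in[\beta]$, or zero if there are none. Then $\vol_Y$ is continuous on $H^{1,1}(Y,\mathbb{R})$, and it is positive exactly on the big classes. This is \cite[Theorem 4.7 and Corollary 4.11]{Bo}, based on \cite{DP}.
\end{itemize}

If $V\not\subset E_{\rm nK}(\alpha)$, then using the current from (I) in \eqref{voldef} gives $\langle\alpha^{\dim V}\rangle_{X|V}>0$. Hence $\Null(\alpha)\subset E_{\rm nK}(\alpha)$. If $[\alpha]$ is not big, then $\langle\alpha^n\rangle_{X|X}\leq\lim_{\ve\downarrow 0}\vol_X(\alpha+\ve\omega)=0$ by (II), and both loci equal $X$. So in Theorems \ref{main} and \ref{general} we may assume that $[\alpha]$ is big, and we must show that each irreducible component of $E_{\rm nK}(\alpha)$ has positive dimension and zero restricted volume.

Next we recall the divisorial Zariski decomposition \cite[Section 3]{Bo2}. For a prime divisor $D$, let $\nu_\ve(D)$ be the infimum of the generic Lelong numbers along $D$ of the currents $T\geq-\ve\omega$ in $[\alpha]$. As $\ve\downarrow 0$, the divisors $N_\ve=\sum_D\nu_\ve(D)D$ increase to an effective $\mathbb{R}$-divisor $N$, supported in $E_{\rm nn}(\alpha)$, and $P=[\alpha]-N$. Writing $[N]$ for the current of integration, Siu's decomposition \cite{Siu} shows that for $T\in[\alpha]$ and $c\geq 0$,
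\begin{equation}\label{siu}
T\geq-\ve\omega\ \Rightarrow\ T+\ve\omega\geq[N_\ve],\qquad T\geq c\omega\ \Rightarrow\ T\geq c\omega+[N].
\end{equation}

The next lemma records what we get by resolving the singularities of $V$.

\begin{lem}\label{setup}
Let $[\alpha]$ be big and let $V$ be an irreducible component of $E_{\rm nK}(\alpha)$. There is a modification $\mu:(\ti{X},\ti{\omega})\to X$ from a compact K\"ahler manifold, which is an isomorphism over the generic point of $V$, such that the proper transform $\ti{V}$ is smooth and the following hold for some $M>0$, some quasi-psh function $\psi$ on $\ti{X}$ and some continuous $r_0:\ti{V}\to[0,1]$.
\begin{itemize}
\item[(a)] $\mu^*\alpha+\ddbar\psi\geq\ti{\omega}+[\mu^*N]$.
\item[(b)] $\psi(x)\geq M\log d(x,\ti{V})-O(1)$ if $d(x,y)\leq r_0(y)$ for some $y\in\ti{V}$.
\item[(c)] There is $\lambda\in\PSH(\ti{V},M\ti{\omega})$ with $\lambda\leq\log r_0$.
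\item[(d)] If $\mu^*\alpha+\ddbar\Phi$ is a K\"ahler current, then $\Phi|_{\ti{V}}\equiv-\infty$.
\end{itemize}
Furthermore, $\dim V>0$.
\end{lem}
\begin{proof}
Let $E=E_{\rm nK}(\alpha)$, and let $\alpha+\ddbar\psi_0\geq c\omega+[N]$, $c>0$, be the current given by (I) and \eqref{siu}. Let $\mu$ be an embedded resolution of $V$, by blowups with smooth centers lying over $V_{\rm sing}$. As usual (see \cite[Lemma 3.5]{DP}), there are a K\"ahler form $\ti{\omega}$ and a function $\xi$ with analytic singularities contained in $\mu^{-1}(V_{\rm sing})$ such that $c\mu^*\omega+\ddbar\xi\geq\ti{\omega}$. Then $\psi=\psi_0\circ\mu+\xi$ satisfies (a).

Write $\mu^{-1}(E)=\ti{V}\cup Z$, where $Z\not\supset\ti{V}$ is the union of the other irreducible components, and let $r_0=\min(1,\frac{1}{2}d(\cdot,Z))$. The \L ojasiewicz inequality gives $\psi\geq M\log d(\cdot,\ti{V}\cup Z)-O(1)$ for all large $M$. If $d(x,y)\leq r_0(y)$ then $d(x,Z)\geq r_0(y)\geq d(x,\ti{V})$, and (b) follows. For (c), take a quasi-psh function on $\ti{X}$ which locally differs by a bounded amount from $\frac{1}{2}\log\sum|f_j|^2$, where the $f_j$ generate the ideal of $Z$ (see \cite[Lemma 2.1]{DP}). Restrict it to $\ti{V}$, subtract a constant, and enlarge $M$. If $Z=\emptyset$ we simply take $r_0=1$ and $\lambda=0$.

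A function $\Phi$ as in (d) descends to the potential of a K\"ahler current in $[\alpha]$. By (I) it equals $-\infty$ on a Zariski open subset of $\ti{V}$, hence on $\ti{V}$. Lastly, if $V$ were a point, then Lemma \ref{glue} with $\theta=\mu^*\alpha-\ti{\omega}$, $w=\psi$, $a=M$, $\vp=0$ and $r=r_0$ would contradict (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that a $k$-dimensional irreducible component $V$ of $E_{\rm nK}(\alpha)$ has $\langle\alpha^k\rangle_{X|V}>0$, and apply Lemma \ref{setup}. We have $V\not\subset E_{\rm nn}(\alpha)$, so $V\not\subset\mathrm{Supp}(N)$. If $T$ is as in \eqref{voldef}, then $T+\ve\omega-[N_\ve]$ is positive by \eqref{siu}, and near the generic point of $V$ it is smooth and equal to $T+\ve\omega$. Pulling it back to $\ti{V}$ and using (II), we get
$$0<\langle\alpha^k\rangle_{X|V}\leq\lim_{\ve\downarrow 0}\vol_{\ti{V}}\big(\mu^*([\alpha+\ve\omega]-N_\ve)\big)=\vol_{\ti{V}}(\mu^*P).$$
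So if $\beta$ is a smooth representative of $\mu^*P$, there are $c>0$ and $\kappa\in\PSH(\ti{V},\beta-c\ti{\omega})$.

Write $\beta+[\mu^*N]=\mu^*\alpha+\ddbar\sigma$, where $\sigma\leq 0$ is quasi-psh and smooth outside $\mathrm{Supp}(\mu^*N)$. By (a), $\psi-\sigma$ defines a $(\beta-\ti{\omega})$-psh function, which is at least $\psi$. Since $P$ is nef, for $0<\ve<1$ there is a smooth function $h$ on $\ti{X}$ with $\beta+\ddbar h\geq-\frac{\ve}{2}\ti{\omega}$. We apply Lemma \ref{glue} to $\ti{V}\subset\ti{X}$ with $a=M\ve$, $r=r_0$ and
$$\theta=\beta-\frac{\ve}{2}\ti{\omega},\qquad w=(1-\ve)h+\ve(\psi-\sigma),\qquad \vp=\kappa+a\lambda.$$
The function $w$ is $\theta$-psh, and $\vp$ is $(\theta-Aa\ti{\omega})$-psh once $\ve$ is so small that $\frac{\ve}{2}+Aa+Ma\leq c$. Condition \eqref{hyp} holds because $\vp(y)-a\log r_0(y)\leq\sup\kappa$ by (c), while $a\log d(x,\ti{V})\leq w(x)+O(1)$ by (b).

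We obtain a $\theta$-psh function $\Phi$ with $\Phi|_{\ti{V}}\not\equiv-\infty$. Then $\mu^*\alpha+\ddbar(\Phi+\sigma)\geq\frac{\ve}{2}\ti{\omega}$ and $(\Phi+\sigma)|_{\ti{V}}\not\equiv-\infty$, which contradicts (d).
\end{proof}

\section{The general case}\label{sect4}
When $P$ is not nef, the smooth function $h$ above has to be replaced by a singular potential $u$, and \eqref{hyp} calls for a lower bound near $V$ in terms of $u|_V$. We obtain one after attenuating the singularities of $u$ by the method of Kiselman \cite{Ki1,Ki2} (see \cite{Dem} for attenuation on compact manifolds). What we need to add is control of the radius on which the bound holds.

\begin{lem}\label{atten}
There is $B>0$, which depends only on $(X,\omega)$, with the following property. Given a closed real $(1,1)$ form $\theta$, $u\in\PSH(X,\theta)$ and $\ve>0$, there are $v\in\PSH(X,\theta+B\ve\omega)$ with $v\geq u$, and a continuous $r_1:X\to[0,1]$, such that
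\begin{equation}\label{att1}
u(y)\leq v(x)+\ve\quad\textrm{whenever }d(x,y)\leq r_1(y),
\end{equation}
\begin{equation}\label{att2}
u\leq v+\ve\log r_1+O(1).
\end{equation}
\end{lem}
\begin{proof}
Cover $X$ by finitely many coordinate balls $U_i$, relatively compact in larger charts, and let $B_i(x,t)$ denote closed Euclidean balls in $U_i$. Fix $C_0>0$ such that any two of the Euclidean distances differ by a factor of at most $e^{C_0}$ on overlaps. Choose smooth $\chi_i\geq 0$ with compact supports $K_i\subset U_i$ and $\max_i\chi_i>3C_0+2$ on $X$, and choose $B$ so that $\ddbar\chi_i\geq-B\omega$.

Write $\theta=\ddbar\rho_i$ on $U_i$. Fix $\delta>0$ so small that every ball of radius $3\delta$ centered in $K_i\cap K_j$, in either chart, lies in $U_i\cap U_j$, that $\rho_i$ oscillates by at most $\ve$ on $B_i(x,3\delta)$ for $x\in K_i$, and that every $y\in X$ has $B_i(y,\delta)\subset K_i$ for some $i$. For $x$ near $K_i$ and $t\leq 0$ let
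$$m_i(x,t)=\max_{B_i(x,\delta e^t)}(u+\rho_i),\qquad v_i(x)=\inf_{t\leq 0}\big(m_i(x,t)-3\ve t\big)-\rho_i(x)\geq u(x).$$
The function $m_i(x,\mathrm{Re}\,\zeta)$ is psh in $(x,\zeta)$, so $m_i$ is convex and nondecreasing in $t$. Kiselman's minimum principle \cite{Ki1} states that the infimum over a half-plane $\{\mathrm{Re}\,\zeta<0\}$ of a psh function of $(x,\zeta)$ which is independent of $\mathrm{Im}\,\zeta$ is psh in $x$. Hence $v_i$ is $\theta$-psh.

On $K_i\cap K_j$, the inclusion $B_j(x,\delta e^{t-C_0})\subset B_i(x,\delta e^t)$ gives $v_j\leq v_i+(3C_0+2)\ve$. So wherever the upper semicontinuous function
$$v(x)=\max_{i:\,x\in K_i}\big(v_i(x)+\ve\chi_i(x)\big)\geq u(x)$$
is finite, a maximizing index has $\chi_i(x)>0$, and $v$ is supported at $x$ by $v_i+\ve\chi_i$. Thus $v$ is $(\theta+B\ve\omega)$-psh.

Let $2r_1(y)$ be the supremum of those $s\in[0,1]$ such that $u(x')\leq v(x)+\ve$ for all $x,x'$ at distance less than $s$ from $y$. Then $2r_1$ is $1$-Lipschitz by the triangle inequality, and \eqref{att1} holds.

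To prove \eqref{att2}, fix $y$ with $u(y)>-\infty$ and $i$ with $B_i(y,\delta)\subset K_i$. Since $m_i(y,\cdot)\geq (u+\rho_i)(y)$, the function $m_i(y,t)-\ve t$ achieves its minimum at some $\tau\leq 0$, and
\begin{equation}\label{tau}
u(y)-\ve\tau\leq m_i(y,\tau)-\ve\tau-\rho_i(y)\leq v_i(y)\leq v(y).
\end{equation}
Let $x\in D:=B_i(y,\delta e^{\tau-3})$. Then $D\subset B_i(x,\delta e^{\tau-2})$ and $B_i(x,\delta e^{\tau-1})\subset B_i(y,\delta e^\tau)$, so by the minimality of $\tau$,
$$m_i(x,\tau-1)-m_i(x,\tau-2)\leq m_i(y,\tau)-m_i(y,\tau-3)\leq 3\ve.$$
By convexity, $m_i(x,t)-3\ve t$ is nonincreasing for $t\leq\tau-2$. The infimum which defines $v_i(x)$ can then be taken over $\tau-2\leq t\leq 0$, and so
$$v(x)+\rho_i(x)\geq v_i(x)+\rho_i(x)\geq m_i(x,\tau-2)\geq\max_D(u+\rho_i).$$
Hence $\sup_D u\leq\inf_D v+\ve$. This shows that $\tau\leq\log r_1(y)+O(1)$, and \eqref{att2} follows from \eqref{tau}.
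\end{proof}

To make use of \eqref{att2} we need to know that $u$ and $v$ are close on $V$, and we will measure this by Monge-Amp\`ere masses. If $Y$ is a compact K\"ahler manifold of dimension $k$ and $u\in\PSH(Y,\eta)$, let
$$I(\eta,u)=\int_Y\langle(\eta+\ddbar u)^k\rangle$$
be the non-pluripolar mass. By \cite[Section 1]{BEGZ}, it is at most $\vol_Y(\eta)$, it does not decrease when a closed semipositive form is added to $\eta$, and it equals $\int_Y(\eta+\ddbar u)_{\rm ac}^k$ when $u$ is smooth outside a proper analytic subset. We will use the following result of Darvas-Di Nezza-Lu \cite[Lemma 4.3]{DDL}:

\begin{itemize}
\item[(III)] Let $[\eta]$ be big, let $u\leq v$ be in $\PSH(Y,\eta)$, and let $b>1$ satisfy $I(\eta,u)>(1-b^{-k})I(\eta,v)$. Then there is $h\in\PSH(Y,\eta)$ with $h+(b-1)v\leq bu$.
\end{itemize}

The use of (III) below to produce a K\"ahler current more singular than $u$ follows Darvas-Xia \cite{DX}.

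\begin{proof}[Proof of Theorem \ref{general}]
Suppose again that $[\alpha]$ is big and that a $k$-dimensional irreducible component of $E_{\rm nK}(\alpha)$ has positive restricted volume. We apply Lemma \ref{setup}, and from now on write $X,V,\omega,\alpha$ for $\ti{X},\ti{V},\ti{\omega},\mu^*\alpha$. All masses are taken on $V$. For $\ve>0$ let
$$J(\ve)=\sup\{I(\alpha+\ve\omega,u|_V)\ |\ u\in\PSH(X,\alpha+\ve\omega),\ u|_V\not\equiv-\infty\}.$$
As $\ve\downarrow 0$ this decreases to a limit $J_0$. The pullback of the original K\"ahler form is at most $C\omega$ for some $C$, so the currents in \eqref{voldef} pull back to competitors for $J(C\ve)$, and $J_0>0$. Since $J(\ve)\leq\vol_V(\alpha+\ve\omega)$, the class $[\alpha|_V]$ is big by (II). Fix $c>0$ and $\kappa\in\PSH(V,\alpha-c\omega)$.

With $B$ as in Lemma \ref{atten} and $\ve>0$ small, set
$$\delta=(B+1)\ve,\qquad \eta=\alpha+\delta\omega,\qquad K=2M(B+1),\qquad a=2M\delta=K\ve.$$
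Choose a competitor $u$ for $J(\ve)$ with mass at least $J_0-\ve$. Lemma \ref{atten} gives $v\in\PSH(X,\eta)$ and $r_1$. Subtracting the same constant from $u$ and $v$, we may assume that $u\leq v\leq 0$. By (a), the function
$$w=(1-2\delta)v+2\delta\psi$$
is $\theta$-psh, where $\theta=\alpha-\delta\omega$. Let $r=r_0r_1$ on $V$. By (c) and \eqref{att2}, at the points of $V$ where $u$ is finite we have
\begin{equation}\label{radius}
a\lambda+K(u-v)\leq a\log r+O(1),
\end{equation}
and in particular $r\not\equiv 0$. By (b) and \eqref{att1}, if $y\in V$ and $d(x,y)\leq r(y)$ then
\begin{equation}\label{lower}
w(x)\geq v(x)+2\delta\psi(x)\geq u(y)+a\log d(x,V)-O(1).
\end{equation}

We now construct $\vp$ by applying (III) twice on $V$. First, $I(\eta,u|_V)\geq J_0-\ve$ and $I(\eta,v|_V)\leq J(\delta)$, and both bounds tend to $J_0>0$ as $\ve\to 0$. Since $K$ is independent of $\ve$, for small $\ve$ we may take $b=2K+1$, and get $h_1\in\PSH(V,\eta)$ with
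$$h_1\leq u+2K(u-v)$$
wherever $u$ is finite.

Second, the mass of $\max(u|_V,\kappa)\in\PSH(V,\eta)$ is at most $\vol_V(\alpha+\omega)$, while $I(\eta,u|_V)\geq J_0/2$. So for some $b>1$ independent of $\ve$ there is $h\in\PSH(V,\eta)$ with $h+(b-1)\kappa\leq bu$. Then $h_2=(h+(b-1)\kappa)/b$ satisfies
$$h_2\leq u,\qquad \eta+\ddbar h_2\geq c'\omega$$
on $V$, where $c'=(1-1/b)c>0$ is independent of $\ve$.

Let $\vp=\frac{1}{2}(h_1+h_2)+a\lambda$. It equals $-\infty$ where $u$ does, and by \eqref{radius} it satisfies $\vp\leq u+a\log r+O(1)$ on $V$. Together with \eqref{lower}, this gives \eqref{hyp}. Moreover, on $V$ we have
$$\theta-Aa\omega+\ddbar\vp\geq\left(\frac{c'}{2}-2\delta-Aa-Ma\right)\omega\geq 0,$$
for $\ve$ small. Lemma \ref{glue} now produces $\Phi\in\PSH(X,\alpha-\delta\omega)$ with $\Phi|_V\not\equiv-\infty$, which contradicts (d).
\end{proof}

\begin{thebibliography}{99}
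\bibitem{BK} Z. B\l ocki, S. Ko\l odziej, {\em On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. {\bf 135} (2007), 2089--2093.
\bibitem{Bo} S. Boucksom, {\em On the volume of a line bundle}, Internat. J. Math. {\bf 13} (2002), 1043--1063.
\bibitem{BoT} S. Boucksom, {\em C\^ones positifs des vari\'et\'es complexes compactes}, Ph.D. thesis, Grenoble, 2002.
\bibitem{Bo2} S. Boucksom, {\em Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. {\bf 37} (2004), 45--76.
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, {\em Monge-Amp\`ere equations in big cohomology classes}, Acta Math. {\bf 205} (2010), 199--262.
\bibitem{CT14} T.C. Collins, V. Tosatti, {\em An extension theorem for K\"ahler currents with analytic singularities}, Ann. Fac. Sci. Toulouse Math. {\bf 23} (2014), 893--905.
\bibitem{CT15} T.C. Collins, V. Tosatti, {\em K\"ahler currents and null loci}, Invent. Math. {\bf 202} (2015), 1167--1198.
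\bibitem{CT22} T.C. Collins, V. Tosatti, {\em Restricted volumes on K\"ahler manifolds}, Ann. Fac. Sci. Toulouse Math. {\bf 31} (2022), 907--947; arXiv:1608.07089.
\bibitem{DDL} T. Darvas, E. Di Nezza, C.H. Lu, {\em The metric geometry of singularity types}, J. Reine Angew. Math. {\bf 771} (2021), 137--170.
\bibitem{DRWXZ} T. Darvas, R. Reboulet, D. Witt Nystr\"om, M. Xia, K. Zhang, {\em Transcendental Okounkov bodies}, arXiv:2309.07584.
\bibitem{DX} T. Darvas, M. Xia, {\em The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. {\bf 28} (2024), 1957--1993.
\bibitem{Dem} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. {\bf 1} (1992), 361--409.
\bibitem{DP} J.-P. Demailly, M. P\u{a}un, {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. {\bf 159} (2004), 1247--1274.
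\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, M. Popa, {\em Restricted volumes and base loci of linear series}, Amer. J. Math. {\bf 131} (2009), 607--651.
\bibitem{HP} C. Hacon, M. P\u{a}un, {\em On the canonical bundle formula and adjunction for generalized Kaehler pairs}, arXiv:2404.12007.
\bibitem{Ki1} C.O. Kiselman, {\em The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. {\bf 49} (1978), 137--148.
\bibitem{Ki2} C.O. Kiselman, {\em Densit\'e des fonctions plurisousharmoniques}, Bull. Soc. Math. France {\bf 107} (1979), 295--304.
\bibitem{Nak} M. Nakamaye, {\em Stable base loci of linear series}, Math. Ann. {\bf 318} (2000), 837--847.
\bibitem{NPSWZ} J. Ning, K. Pang, H. Sun, Z. Wang, X. Zhou, {\em On the extension of K\"ahler currents on compact complex manifolds}, arXiv:2608.01330.
\bibitem{NWZ} J. Ning, Z. Wang, X. Zhou, {\em On the extension of K\"ahler currents on compact K\"ahler manifolds: holomorphic retraction case}, arXiv:2105.08224.
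\bibitem{Ri} R. Richberg, {\em Stetige streng pseudokonvexe Funktionen}, Math. Ann. {\bf 175} (1968), 257--286.
\bibitem{Siu} Y.-T. Siu, {\em Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. {\bf 27} (1974), 53--156.
\bibitem{To} V. Tosatti, {\em Nakamaye's theorem on complex manifolds}, arXiv:1603.00319.
\bibitem{Vu} D.-V. Vu, {\em Derivative of volumes of big cohomology classes}, arXiv:2307.15909.
\bibitem{WN} D. Witt Nystr\"om, {\em Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes}, arXiv:2103.03660.
\end{thebibliography}

\end{document}
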